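\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}\newcommand{\p}{\mathfrak p}
\newcommand{\sL}{\mathsf L}\newcommand{\sH}{\mathsf H}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\title[Congruence relations and partial weight one]{On Atkin and Swinnerton-Dyer congruence relations and Hilbert modular forms of partial weight one}
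\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Long proved that the Scholl representation attached to the weight 3 cuspforms for the noncongruence group $\G_6$ is automorphic. Here we prove automorphy in weight 3 for every Fermat group. The two-dimensional pieces of these representations can have repeated Hodge--Tate weights, and the corresponding Hilbert modular forms then have partial weight one. Their Hecke polynomials give three-term Atkin and Swinnerton-Dyer type congruences.

The result follows from the automorphy of the whole five-parameter family of rank two ${}_3F_2(1)$ motives, with no regularity or parity hypothesis. This family also accounts for all of Long's groups $\G_n$.
\end{abstract}
\maketitle

\section{Introduction}

Scholl \cite{Sch} attached $l$-adic Galois representations to spaces of noncongruence cuspforms, and these are expected to be automorphic. For the weight 3 forms on the cyclic covers $\G_n$ of $\G^1(5)$, automorphy was proved for $n=2,3$ in \cite{LLY}, for $n=4$ in \cite{ALL}, and for $n=6$ by Long \cite{Lon}. Long also showed that the two-dimensional eigenspaces $\W_\chi$ of the covering group give three-term congruences. Automorphy lifting theorems were brought to the subject in \cite{ALLL}, and Li, Liu and Long \cite{LLL} obtained potential automorphy for an infinite family.

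These lifting theorems require distinct Hodge--Tate weights. For $\W_\chi$ this means that each Galois conjugate of $\chi$ carries exactly one cuspform. The condition holds for $\G_n$. It fails for the Fermat groups $\Phi_n$, where the number of cuspforms varies between 0, 1 and 2. We prove automorphy without this condition and without enlarging the ground field. Put $L_N=\Q(\zeta_N)$ and let $F_N$ be its maximal real subfield.

\begin{theorem}\label{thm:main}
Let $\G$ be $\Phi_n$ or $\G_n$, with $n$ arbitrary.

(1) Up to semisimplification, the Scholl representation of $S_3(\G)$ is attached to an automorphic representation of $GL_{2\dim S_3(\G)}$ over $\Q$.

(2) Let $\chi$ have order $N>2$ and let $\dim\W_\chi=2$. Then $\W_\chi$ is attached to an automorphic representation $\Pi_\chi$ of $GL_2$ over $L_N$. Unless $\Pi_\chi$ is a sum of two Hecke characters or is induced from one, it is a twist of the base change of a Hilbert newform over $F_N$. The weight of this newform at $\sigma$ is 3 if $\dim S_3(\G,\chi^\sigma)=1$, and is 1 otherwise.

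(3) For such $\chi$ and almost every prime $p$, let $r$ be the order of $p$ modulo $N$. For every $\sum a(m)w^m\in S_3(\G,\chi)$ with rational $p$-integral coefficients,
\begin{equation}\label{eq:asd}
\frac{a(mp^r)-A\,a(m)+B\,a(m/p^r)}{(pm)^2}\qquad(m\ge1)
\end{equation}
is integral at a place above $p$, where $T^2-AT+B$ is the Hecke polynomial of $\Pi_\chi$ at a prime above $p$. If $p\equiv-1\bmod N$ and $\dim S_3(\G,\chi)=1$, then $S_3(\G,\chi)\oplus S_3(\G,\bar\chi)$ has a $p$-adic basis satisfying the congruences in their original form, with $r=1$ and polynomials $T^2\pm\sqrt{A-2p^2}\,T-p^2$.
\end{theorem}

The paper is arranged as follows. In Section \ref{sec:family} we place the spaces $\W_\chi$ in a family $W(x)$, $x\in(\Q/\Z)^5$, whose periods are the values ${}_3F_2(a,b,c;d,e;1)$. We call $x$ generic if ten explicit linear forms do not vanish at $x$. Theorem \ref{thm:main} is a consequence of the following result, proved in Section \ref{sec:mod}.

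\begin{theorem}\label{thm:W}
Let $x$ be generic of order $N>2$. Then one of the following holds.

(a) $W(x)^{ss}$ is a sum of two algebraic Hecke characters, or is induced from one.

(b) $W(x)$ is attached to a twist of the base change to $L_N$ of a holomorphic cuspidal representation $\pi$ of $GL_2$ over $F_N$. The weight of $\pi$ at each real place is one more than the difference of the Hodge--Tate weights of $W(x)$.
\end{theorem}

Sections \ref{sec:q}--\ref{sec:lift} prove the lifting theorem that we need. It has no local hypothesis at $p$ on the representation being lifted. We show that the $q$-series formed from the Frobenius traces has very good $p$-adic approximations by quasimodular forms. Its coefficients are algebraic integers of polynomial size, and a transcendence argument then shows that it comes from a modular form.

Several ideas are borrowed. Chains of congruences between hypergeometric motives go back to Darmon \cite{Dar}, and are used for ${}_2F_1$ motives in \cite{Hyp}. Auxiliary dihedral primes come from Khare and Wintenberger \cite{KW}. Arithmetic algebraization was applied to modular forms by Calegari, Dimitrov and Tang \cite{CDT}; we use Laurent's interpolation determinants and Gelfond's resultant argument. The passage through the ordinary locus follows Pan \cite{Pan}. Lemma \ref{lem:GK} is a theorem of Sorgdrager \cite{Sor} for $p>2$ and a single place, and we use it in the manner of Gee and Newton \cite{GN}. See \cite{Jia} for a geometric approach to classicality, and \cite{Ros} for reducible ${}_3F_2(1)$ motives.

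We prove nothing about eigenspaces of dimension greater than two, or about two-dimensional ones outside the family $W(x)$. Unlike \cite{Lon}, we do not make the $p$-adic basis in (3) explicit.

Frobenius elements are geometric, $\epsilon$ is the cyclotomic character, and $q_v$ is the norm of a prime $v$. A \emph{soluble extension} is a totally real extension which is a tower of cyclic ones. The weights $k_\sigma\ge1$ of a Hilbert modular form need not have equal parity. We write $\tau=\Tr^2/\det$ for the invariant function on $PGL_2$, and $\tau(\pi_v)$ for its value on a Satake parameter. The letters $C$ and $\varepsilon$ denote positive constants which may change from line to line.

\section{Character groups and the representations $W(x)$}\label{sec:family}

\subsection{The family}
Let $X$ be the open subset of the plane on which
$$(f_1,\dots,f_5)=(u_1,\ 1-u_1,\ u_2,\ 1-u_2,\ 1-u_1u_2)$$
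are invertible. It is affine, with Euler characteristic 2. Let $x\in(\Q/\Z)^5$ have order $N$, and let $\lambda$ be a finite place of a number field $E\subset\C$ containing $L_N$. Let $\mathcal L_x$ be the Kummer $E_\lambda$-sheaf of $\prod f_i^{x_i}$, and put $W(x)=H^2(X_{\overline\Q},\mathcal L_x)$. This is a representation of $G_{L_N}$.

Blow up $\mathbb P^1\times\mathbb P^1$ at $(1,1)$, $(0,\infty)$ and $(\infty,0)$. The boundary of $X$ becomes a union of ten lines with normal crossings over $\Z$. The exponents of $\mathcal L_x$ along them are $x_1,\dots,x_5$ and
$$x_2+x_4+x_5,\quad -x_1-x_2-x_5,\quad -x_3-x_4-x_5,\quad x_1-x_3-x_4,\quad x_3-x_1-x_2.$$
We call $x$ \emph{generic} if none of the ten is zero. Then cohomology with and without compact support agree. So $W(x)$ is two-dimensional, de Rham, pure of weight 2, and unramified outside $N$ and the prime below $\lambda$.

The Frobenius traces are character sums over $X$. Hence $W(x)$ is an integral compatible system, and
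\begin{equation}\label{eq:cong}
W(x)^{ss}\equiv W(x')^{ss}\bmod\lambda\quad\text{if $\lambda\mid p$ and $x-x'$ has $p$-power order}
\end{equation}
for generic $x,x'$, over a common cyclotomic field.

Call a generic $x$ \emph{big} if the projective image of $W(x)$ is Zariski dense in $PGL_2$. Otherwise $W(x)^{ss}$ becomes a sum of algebraic Hecke characters over a finite extension, so the notion is independent of $\lambda$. We call a big $x$ \emph{automorphic} if it satisfies Theorem \ref{thm:W}(b).

\subsection{The groups $\Phi_n$ and $\G_n$}
Let $\G^0$ be the free group generated by $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$, so that $\G(2)=\pm\G^0$. Its universal elliptic curve is $Y^2=u_2(u_2-1)(1-u_1u_2)$, where $u_1$ is the Legendre modulus. The Fermat group $\Phi_n$ is the kernel of $\G^0\to(\Z/n)^2$. Its modular curve is obtained by adjoining $n$th roots of $u_1/16$ and $1-u_1$. It is noncongruence if $n\nmid8$, and every character group of $\G^0$ contains some $\Phi_n$.

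Let $\chi$ be the character of $u_1^a(1-u_1)^b$, and let $c\equiv\frac12-a-b$, with $a,b,c\in(0,1]$. Then $\dim S_3(\Phi_n,\chi)=\frac52-a-b-c$. The dimension of $\W_\chi$ is 2 minus the number of integers among $a,b,c$. For example, $(\frac1{12},\frac16,\frac14)$ carries two cuspforms, while its conjugate $(\frac5{12},\frac56,\frac14)$ carries one. We set $x_\chi=(a,b,\frac12,\frac12,\frac12)$.

The universal curve for $\G^1(5)$ is $Y^2+(1-t)UY-tY=U^3-tU^2$, and $\G_n$ is obtained by adjoining $t^{1/n}$. For $\chi\ne1$ we have $\dim\W_\chi=2$ and $\dim S_3(\G_n,\chi)=1$ \cite[\S3]{Lon}. The substitution $U=t/u_1$, $Y=t^2/(u_1^2u_2)$ turns the equation into $t=-f_1f_2f_3f_4/f_5$. For the character $\chi$ of $t^a$ we set $x_\chi=(a,a,a,a,-a)$.

\begin{lemma}\label{lem:scholl}
If $\dim\W_\chi=2$, then $x_\chi$ is generic and $\W_\chi$ is a twist of $W(x_\chi)$ by a character of finite order.
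\end{lemma}
\begin{proof}
The ten exponents lie in $\{a,b,c,\frac12\}$ in the first case and in $\{\pm a\}$ in the second, so $x_\chi$ is generic. The equations above make the elliptic modular surface birational to a Kummer cover of $X$. Scholl's space has only the Hodge types $(2,0)$ and $(0,2)$. It therefore lies in the transcendental part of $H^2$, which injects into the cohomology of this cover. So $\W_\chi$ embeds in the twist of $W(x_\chi)$ determined by the constants $16$ and $-1$. The dimensions agree.
\end{proof}

\subsection{Descent to a totally real field}
Let $x$ be generic of order $N>2$. Let $F\supset F_N$ be totally real, put $L=F(\zeta_N)$, and assume that $E$ contains the normal closure of $L$.

\begin{lemma}\label{lem:r}
The projectivization of $W(x)$ extends to a totally odd homomorphism $r_x:G_F\to PGL_2(E_\lambda)$. For $v\nmid N$, the number $\tau_v=\tau(r_x(\Frob_v))$ lies in $E$ and is independent of $\lambda$. Its conjugates have absolute value at most 4, and $q_v^4\tau_v$ is integral.
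\end{lemma}
\begin{proof}
The group $G_F$ acts on $V=W(x)(1)\oplus W(-x)(1)$ and preserves the cup product, which is symmetric. The two summands are isotropic. They are preserved by $G_L$ and exchanged by the other elements. Complementary isotropic planes lie in the same ruling, so $G_F$ acts through $SO(V)$.

Write $V=V_1\otimes V_2$, the summands being $V_1$ tensored with two lines of $V_2$. An element $g$ acts as $\alpha\otimes\beta$ with $\det\alpha\det\beta=1$, and we let $r_x(g)$ be the class of $\alpha$. If $g\notin G_L$, then $\beta$ is antidiagonal and $\beta^2=-\det\beta$. Hence
$$\tau(r_x(g))=2-\Tr\big(g^2\mid W(x)(1)\big).$$
This vanishes for a complex conjugation. The other assertions follow from the properties of $W(x)$.
\end{proof}

For an ideal $\mathfrak n=\prod v^{j_v}$ prime to $N$, put
$$\tau(\mathfrak n)=\prod_v(\Tr\mathrm{Sym}^{j_v}\alpha_v)^2/(\det\alpha_v)^{j_v},$$
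where $\alpha_v$ represents $r_x(\Frob_v)$. Each factor is an integral polynomial of degree $j_v$ in $\tau_v$. We write $\nu^e=\prod_\sigma\sigma(\nu)^{e_\sigma}$, where $\sigma$ runs over the embeddings of $F$.

\begin{lemma}\label{lem:square}
There are integers $M$ and $e_\sigma$ such that $\nu^e\tau((\nu))$ is a square in $\cO_E$ for every totally positive $\nu\in1+M\cO_F$.
\end{lemma}
\begin{proof}
The determinant of $W(x)$ is an algebraic Hecke character of weight 4. So its exponents at the two embeddings of $L$ above $\sigma$ have the same parity. Choose $e_\sigma\ge4$ of this parity. Then $\nu^e\tau((\nu))$ is integral. Choose $M$ so that $\nu$ is a square unit at the places dividing $N$.

Let $\lambda$ lie over a large prime $l$ which is prime to $\nu$. Consider the character $\det r_x$, with values in $E_\lambda^\times/E_\lambda^{\times2}$. If $\tau((\nu))\neq0$, its square class is the value of this character on $(\nu)$. By reciprocity, this is its value on the local unit $\nu\in(\cO_F\otimes\Z_l)^\times$. That unit is a norm from $L$, and $\det r_x=\det W(x)$ on $G_L$. So the value is the class of $\nu^e$. Thus $\nu^e\tau((\nu))$ is a square in almost every $E_\lambda$, hence in $E$.
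\end{proof}

We write $\bar r_x$ for the reduction of $r_x$. We shall often use the following fact.

\smallskip
(R) \emph{Two homomorphisms to $PGL_2$ of an algebraically closed field are conjugate if they have the same $\tau$ on a normal subgroup on which one of them has nonsolvable image.}
\smallskip

On the subgroup, apply the Brauer--Nesbitt theorem to the adjoint representations, or in characteristic 2 to the lifts to $SL_2$. The conjugacy extends to the whole group because the centralizer of the image is trivial.

\section{Modularity of integral $q$-series}\label{sec:q}

\subsection{Quasimodular forms}
Let $F$ be totally real of degree $d>1$. Put $q^\nu=\exp(2\pi i\sum\sigma(\nu)z_\sigma)$ and $\theta_\sigma=(2\pi i)^{-1}\partial/\partial z_\sigma$. The order $\ord g$ of a $q$-series is the least $\Tr\nu$ in its support; this is a valuation. Fix a prime $p$ and an isomorphism $\overline\Q_p\cong\C$.

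Let $\mathcal A$ be the algebra generated by the holomorphic forms of all weights for $\G_1(M')$, where $p\mid M'$, and by their derivatives. We recall some standard facts.

The algebra $\mathcal A$ is graded by weights $w\in\Z^d$. It has derivations $\sH_\sigma$ and $\sL_\sigma$, where $\sH_\sigma$ multiplies by $w_\sigma$, $\sL_\sigma$ kills modular forms, and $[\sL_\sigma,\theta_{\sigma'}]=\delta_{\sigma\sigma'}\sH_\sigma$. Its fraction field is obtained from the field generated by modular forms, which has transcendence degree $2d$, by adjoining $d$ independent variables. The $\sL_\sigma$ are the partial derivatives in these variables. The sum $\mathcal A_K$ of the pieces with all $w_\sigma\le K$ has dimension $O(K^{3d})$.

For $u\in1+M'(\cO_F\otimes\Z_p)$, let $\langle u\rangle$ be the automorphism of $\mathcal A$ which multiplies the piece of weight $w$ by $u^w$. By the $q$-expansion principle on the Igusa tower, it preserves $p$-integrality of $q$-expansions (\cite[\S\S1.9, 1.10, 2.6]{Kat}, \cite[\S5]{DR}). So it extends to the $p$-adic closure of $\mathcal A$.

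\begin{lemma}\label{lem:zero}
A nonzero $g\in\mathcal A_K$ has $\ord g\le CK^{6d}$.
\end{lemma}
\begin{proof}
The functions $g(\gamma z)$, $\gamma\in\G_1(M')$, are linear combinations of the $z^i\sL^jg_w$ with $i_\sigma,j_\sigma,w_\sigma\le K$. So their span has a basis $g=g_1,\dots,g_m$ with $m=O(K^{3d})$.

Run through the multi-indices $\alpha$ in a graded monomial order. Keep the row $(\theta^\alpha g_i)_i$ if it is independent of the earlier rows over the meromorphic functions. We keep $m$ rows, all with $|\alpha|<m$. Under $z\mapsto\gamma z$ each row is multiplied by $(cz+d)^{2\alpha}$, up to earlier rows and a constant change of basis. Hence their determinant is a nonzero modular form of total weight at most $2m^2$ for the commutator subgroup of $\G_1(M')$, which is a congruence subgroup \cite{Ser}.

The first column shows that this form has order at least $\ord g$. On the other hand, the order of a nonzero modular form is at most a constant times its total weight. This follows by intersecting its divisor with an ample class on a fixed toroidal compactification.
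\end{proof}

\subsection{The criterion}
\begin{theorem}\label{thm:q}
Let $M>1$, let $a:1+M\cO_F\to\C$ satisfy $a(1)=1$, and put $f=\sum_{\nu\gg0}a(\nu)q^\nu$. Assume the following.

(i) $a(\mu\nu)=a(\mu)a(\nu)$ for coprime $\mu,\nu$, and $a(\varpi)^2\ne a(\varpi^2)$ for prime elements $\varpi$.

(ii) For $\nu\gg0$, the $a(\nu)$ are integers of a fixed number field, and their conjugates are $O((\Tr\nu)^C)$.

(iii) For each $j\ge1$, $f$ is congruent modulo $p^j$ to an element of $\mathcal A_{Cj}$. Moreover $\langle u\rangle f=u^hf$ for some $h\in\Z^d$.

Then, for some $i\in\Z_{\ge0}^d$, the series $\theta^{-i}f=\sum a(\nu)\nu^{-i}q^\nu$ is a Hilbert modular form of weight $h-2i$ for a congruence subgroup.
\end{theorem}
\begin{proof}
\emph{Step 1: $f$ is algebraic over $\mathcal A$.} Put $n=3d$ and $B=12d+2$. Choose algebraically independent $g_1,\dots,g_n\in\mathcal A$ whose coefficients satisfy (ii). Let $m\asymp K^{n+1}$ be the number of monomials of degree at most $K$ in $g_1,\dots,g_n,f$.

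Suppose that their coefficients with $\Tr\nu\le K^B$ form a matrix of rank $m$, and let $\Delta$ be a nonzero maximal minor. By (ii), all conjugates of $\Delta$ are at most $\exp(CmK\log K)$. By (iii), $f=\sum_{i\ge0}p^if^{(i)}$ with $f^{(i)}\in\mathcal A_{C(i+1)}$ integral. So each monomial is congruent modulo $p^j$ to an element of $\mathcal A_{C(K+j)}$. For $j=\lfloor K^{1+1/(2n)}\rfloor$ this space has dimension $O(K^{n+1/2})$, which is less than $m/2$. Hence $v_p(\Delta)\ge jm/2$. This contradicts the product formula when $K$ is large.

Thus, for every large $K$, some nonzero polynomial of degree at most $K$ has order greater than $K^B$ at $(g,f)$. It has an irreducible factor $P_K$ with $\ord P_K(g,f)>K^{B-1}$. By Lemma \ref{lem:zero}, $P_K$ involves the last variable. If $P_K$ and $P_{K+1}$ were not proportional, their resultant in that variable would give a nonzero element of $\mathcal A_{CK^2}$ of order greater than $K^{12d+1}$. Lemma \ref{lem:zero} excludes this. So $P_K$ is eventually constant up to scalars, and it vanishes at $(g,f)$.

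Let $\mathcal K$ be the field generated by the quasimodular forms of all congruence levels. The derivations $\theta_\sigma,\sH_\sigma,\sL_\sigma$ extend uniquely to the meromorphic functions algebraic over $\mathcal K$, and the extension of $\theta_\sigma$ is the usual derivative. By uniqueness, $\theta_\sigma\sL_\sigma$ still commutes with the substitutions $z\mapsto\alpha z+\beta$, for $\alpha,\beta\in F$ and $\alpha\gg0$.

By (iii), the ideal of relations of $f$ over $\mathcal A$ is homogeneous when $f$ is given weight $h$. Applying $\sH_\sigma$ to a homogeneous relation of least degree gives $\sH_\sigma f=h_\sigma f$.

\emph{Step 2: $g=\theta_\sigma\sL_\sigma f$ is a multiple of $f$.} The function $g$ is a quotient of convergent $q$-series. For a generic $t\in\mathbb R_{>0}^d$, one term of the denominator dominates when $\mathrm{Im}\,z$ is large and its direction is near $t$. In that region $g=\sum b(\nu)q^\nu$, and $\sum t_\sigma\sigma(\nu)$ is bounded below on the support.

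Projections to residue classes are linear combinations of translations, so they commute with $\theta_\sigma\sL_\sigma$. In particular $b$ is supported on $1+M\cO_F$. For $\nu$ in this set and a sufficiently divisible ideal $\mathfrak n$, the part of $f$ supported on $\nu(1+\mathfrak n)$ is
$$f_\nu=a(\nu)\sum_{\mu\in1+\mathfrak n,\ \nu\mu\gg0}a(\mu)q^{\nu\mu}.$$
So $a(\nu)=0$ implies $b(\nu)=0$. Also $a(\nu')f_\nu(\nu'z/\nu)=a(\nu)f_{\nu'}(z)$ when $\nu'/\nu\gg0$, and $g$ satisfies the same relation. If the direction of $\nu'/\nu$ lies in a fixed small neighbourhood of $(1,\dots,1)$, the two regions of expansion overlap. We then get $a(\nu')b(\nu)=a(\nu)b(\nu')$.

By Hecke's equidistribution theorem, totally positive prime elements of $1+M\cO_F$ have dense directions. For two of them, (i) shows that one of $a(\varpi^2)$, $a(\varpi\varpi')$, $a(\varpi'^2)$ is nonzero. Hence, in each orthant, the $\nu$ with $a(\nu)\ne0$ either do not exist or have dense directions. It follows that $b/a$ is constant on each orthant. The lower bound on the support forces this constant to vanish outside the positive orthant, which proves the claim.

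\emph{Step 3.} By Step 2, $\sL_\sigma f=\gamma_0\theta_\sigma^{-1}f$ for a constant $\gamma_0$. If $\gamma_0\neq0$, then $\theta_\sigma^{-1}f$ is algebraic and satisfies (i), so we may repeat the argument. We get $\sL_\sigma\theta_\sigma^{-j}f=\gamma_j\theta_\sigma^{-j-1}f$ as long as the earlier constants are nonzero. The commutation relation gives $\gamma_{j+1}-\gamma_j=2j+2-h_\sigma$.

Suppose that no $\gamma_j$ vanishes. Then the coefficient of $q^1$ in $\sum_jT^j\sL_\sigma^jf/j!$ is $\sum_j\gamma_0\cdots\gamma_{j-1}T^j/j!$, which diverges for $T\neq0$. But let $P\in\mathcal A[Y]$ be a relation of least degree. The first series is a root of the polynomial $e^{T\sL_\sigma}P\in\mathcal A[T,Y]$. By the implicit function theorem it converges for small $T$, uniformly on a torus $\mathrm{Im}\,z=\text{const}$ on which $P'(f)\ne0$. This is a contradiction.

Treating each $\sigma$ in turn, we find $i$ such that $g=\theta^{-i}f$ is algebraic over $\mathcal K$, has weight $k=h-2i$, and is killed by every $\sL_\sigma$. The coefficients of its monic minimal polynomial are then meromorphic modular forms of weights $k,2k,\dots$. So $g$ has finitely many translates $g|_k\gamma$ under a congruence subgroup. Its stabilizer has finite index, and is a congruence subgroup by \cite{Ser}. As $g$ is holomorphic and $d>1$, it is a Hilbert modular form.
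\end{proof}

\section{Approximation by classical forms}\label{sec:approx}

Let $\cO$ be the ring of integers of a sufficiently large finite extension $\mathbb E$ of $\Q_p$, with residue field $\F$. Let $\rho:G_F\to GL_2(\cO)$ have determinant $\epsilon^{-1}$ and be unramified outside a finite set $S$ containing the set $\Sigma$ of places above $p$. We assume:

\smallskip
(H) \emph{$\bar\rho$ is modular, it is absolutely irreducible on $G_{F(\zeta_p)}$, and its projective image has an element of prime order greater than 5. If $p=2$, then its image is nonsolvable and it has a nearly ordinary modular lift.}
\smallskip

Here ``modular'' refers to regular algebraic cuspidal representations. In this section we also assume that $d$ is even and that, for $v\in\Sigma$, the restriction $\bar\rho|_{G_v}$ is trivial and $d_v=[F_v:\Q_p]>2|\Sigma|$.

Let $R$ be the universal deformation ring with determinant $\epsilon^{-1}$, unramified outside $S$. Under (H) the following results are known.

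\begin{itemize}
\item[(A)] The quotient of $R$ for deformations which are semistable with Hodge--Tate weights $\{0,1\}$ at $\Sigma$ is finite over $\cO$ (main theorem of \cite{EGPZ}).
\item[(B)] A point of $R[1/p]$ which is nearly ordinary and potentially crystalline with these weights is modular. For $p>2$ see \cite[Th\'eor\`eme 3.2.2]{BD}, which rests on work of Kisin, Gee, Barnet-Lamb and Geraghty. For $p=2$ see \cite[\S5]{All}.
\item[(C)] At such a point $H^1_f(F,\ad^0)=0$ \cite[Theorem B]{NT}. Since the local components of a cuspidal representation are generic, the tangent space of $R[1/p]$ there has dimension at most $2d$.
\end{itemize}

\subsection{An ordinary point}
The global Euler characteristic formula for $\ad^0\rho$ shows that $\rho$ lies on an irreducible component $\Spec R_0$ of $\Spec R$ with $\dim R_0\ge2d+1$.

\begin{prop}\label{prop:z}
$\Spec R_0$ contains a modular point $z$ of weight 2. At this point $R[1/p]$ is regular of dimension $2d$.
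\end{prop}
\begin{proof}
Put $n=|\Sigma|$. Let $Y\subset(\mathbb P^1)^n_{R_0}$ parametrize a $G_v$-stable line for each $v\in\Sigma$, and let $\chi_v$ be the characters of these lines. The ring $\cO(Y)$ is finite over $R_0$. Through the restrictions of the $\chi_v$ to inertia, it is an algebra over $\Lambda_0=\cO[[\prod_v\cO_{F_v}^\times(p)]]$, which has dimension $d+1$.

We claim that $\cO(Y)$ is finite over $\Lambda_0$. Otherwise we get a nonconstant deformation to some $\F'[[t]]$ which is triangular at each $v\in\Sigma$, with $\chi_v$ unramified. Lift $\chi_v$ to an unramified character $\tilde\chi_v$ over $\cO'[[t]]$, taking $\tilde\chi_v=1$ if $\chi_v=1$. The group
$$H^2(G_v,\tilde\chi_v^2\epsilon)=\cO'[[t]]/(\tilde\chi_v^2(\Frob_v)-1)$$
has no $p$-torsion, so the extension class lifts. All characteristic zero points of the lift are semistable with weights $\{0,1\}$. The deformation therefore factors through the finite ring in (A), a contradiction.

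The group $G_v$ acts through its maximal pro-$p$ quotient, which has $d_v+2$ generators. So $Y$ is locally cut out by $d+2n$ equations, and $\dim\cO(Y)\ge d+1-2n$. The locus in $\Spec\Lambda_0$ where $\chi_v^2\epsilon\in\{1,\epsilon^{\pm1}\}$ on inertia has dimension at most $d+1-d_v$, which is smaller. Hence $Y$ has a point $\xi$ outside all these loci. We may assume that it lies over a one-dimensional prime of $R_0$ and that its residue field is a local field.

Near $\xi$, the ideal $I_v$ of the condition at $v$ is generated by the lower left matrix entries in an adapted basis. These entries form a cocycle for the character $\chi_v^{-2}\epsilon^{-1}$, whose values span $I_v/\mathfrak m_\xi I_v$. By local duality and the local Euler characteristic formula, the scalar cocycles form a space of dimension $d_v+1$. So $d+n$ equations suffice at $\xi$, and $\dim\cO_{Y,\xi}\ge(2d+n)-(d+n)=d$.

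At $\xi$ the two local characters are distinct, so $Y\to\Spec\Lambda_0$ is quasi-finite there. Its image, which is closed, thus contains an irreducible component of $\Spec\Lambda_0$. Take a point $z$ of characteristic zero at which each $\chi_v$ has finite order greater than 2 on inertia, and apply (B) and (C).
\end{proof}

\subsection{A dimension bound}
Let $Z_0=\mathrm{diag}(1,-1)$ and let $Z_\pm$ be twice the elementary nilpotent matrices. For a large integer $c$, let $G\subset PGL_2(F\otimes\Q_p)$ be the exponential of $p^c$ times their $\cO_F\otimes\Z_p$-span. Put $\Lambda=\cO[[G]]$ and $\Lambda'=\Lambda[1/p]$. The distribution algebra $\D$ of $G$ is faithfully flat over $\Lambda'$ \cite{ST}. For each $\sigma$ it contains a Casimir element $C_\sigma$, whose leading part is the quadratic form $Q=Z_0^2+Z_+Z_-$ in the $\sigma$-components.

Choose an ordered basis $g_i$ of $G$ and rational weights $1\le\omega_i<p$, and put $b_i=g_i-1$. For small rational $s>0$, let $\D_s$ be the completion of $\Lambda'$ for the valuation
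$$\textstyle\sum c_\alpha b^\alpha\mapsto\min\big(v_p(c_\alpha)+s\sum\omega_i\alpha_i\big).$$
It receives a map from $\D$. Since $[G,G]\subset G^{p^c}$, its graded ring is the commutative polynomial ring $(\mathrm{gr}\,\mathbb E)[X_i]$, as in \cite[\S4]{ST}.

\begin{lemma}\label{lem:GK}
Let $\N$ be a finitely generated $\Lambda'$-module such that each $C_\sigma$ acts by a scalar on $\D\otimes\N$. Then $\Ext^i(\N,\Lambda')=0$ for $i<2d$.
\end{lemma}
\begin{proof}
For $v\in\Sigma$, with ramification index $e_v$, take the $\Z_p$-basis $\varpi_v^i\alpha_j$ of $\cO_{F_v}$. Here $0\le i<e_v$, and the $\alpha_j$ are a basis of the maximal unramified subring. Choose rational numbers $\omega_m$ close to $p^{m/e_v}$, with $\omega_0=1$, $\omega_{m+e_v}=p\omega_m$, and strictly increasing differences. Give the three generators $\exp(p^c\varpi_v^i\alpha_jZ_*)$ the weight $\omega_i$, and let $X_{ij}$ be the corresponding triple of variables.

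Let $\N_0$ be a $\Lambda$-lattice in $\N$. Let $\overline\N$ be the graded $\F[X]$-module of $\N_0\otimes\F$ for a good filtration. It suffices to show that its support has dimension at most $d$.

Lift a graded free resolution of $\overline\N$ to a filtered resolution of $\N_0\otimes\F$, and then to a resolution of $\N_0$. For small $s$, the terms which vanish over $\F$ do not affect the symbols of the differentials in $\D_s$. The graded complex is therefore exact, and $\mathrm{gr}(\D_s\otimes\N)=\overline\N\otimes\mathrm{gr}\,\mathbb E$.

Fix $v$ and an embedding $\sigma$ of $F_v$. The basis dual to $\varpi_v^i\alpha_j$ under the trace is $\beta_i\alpha_j^*$, with $v_p(\beta_i)=v_p(\beta_0)-i/e_v$. The $\sigma$-component of $p^cZ_*$ is $\sum\sigma(\beta_i\alpha_j^*)\log(1+b_{ij})$. Only the terms $b_{ij}^{p^n}/p^n$ of the logarithms can dominate. With $m=i+ne_v$, their contribution has valuation $s\omega_m-m/e_v$ up to a constant. Its symbol, for the three $Z_*$ together, is a unit times the triple
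$$\textstyle Y_m=\sum_j\overline{\sigma(\alpha_j^*)}\,X_{ij}^{p^n}.$$

Take $m$ large and $s=1/(e_v(\omega_{m+1}-\omega_m))$. By convexity, the minimum is attained exactly at $m$ and $m+1$, and it is very negative. So $Q(u Y_m+u'Y_{m+1})$ kills $\overline\N\otimes\mathrm{gr}\,\mathbb E$ for some units $u,u'$. Its three terms have different weights, so each of them kills $\overline\N$. Thus, on the support, all $Y_m$ with $m$ large are isotropic and consecutive ones are orthogonal. The conic $Q=0$ is smooth, even for $p=2$. Hence consecutive nonzero $Y_m$ are proportional.

Any $d_v$ consecutive $Y_m$ determine the coordinates at $v$, and $Y_{m+d_v}$ is the $q_v$th power of $Y_m$. If no $Y_m$ vanishes, their common direction is rational over $\F_{q_v}$, which leaves $d_v$ parameters. Otherwise, each maximal cyclic run of $l$ nonzero terms has $l+1$ parameters and is followed by a zero. Again there are at most $d_v$ parameters. Summing over $v$ proves the lemma.
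\end{proof}

\subsection{The estimate}
Let $\mathbb B$ be the definite quaternion algebra over $F$ which is split at all finite places, and put $P\mathbb B^\times=\mathbb B^\times/\mathbb G_m$. Choose a tame level $U^p$, maximal outside $S$, at which $z$ occurs. For $c$ large, $P\mathbb B^\times(F)\backslash P\mathbb B^\times(\mathbb A_f)/U^p$ is a finite union of free $G$-orbits.

Let $\M$ be the localization at $\bar\rho$ of the module of $\cO$-valued measures on this set. It is finite free over $\Lambda$, and $R$ acts on it through the Hecke algebra.

Let $\mathcal P_K$ be the $\bar\rho$-part of the space of functions which, on each orbit, are polynomials of degree at most $K$ in the entries of the adjoint representation. It is spanned by eigenvectors belonging to Hilbert newforms of bounded level, trivial character and even weights $2\le k_\sigma\le2K+2$. Let $I_K\subset R$ be its annihilator.

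\begin{prop}\label{prop:est}
Every $T\in I_K$ satisfies $v_p(T(\rho))\ge\varepsilon K-C$.
\end{prop}
\begin{proof}
Let $\p\subset R[1/p]$ be the ideal of $z$, and let $y_1,\dots,y_{2d}\in R$ be local parameters at $z$.

\emph{Step 1: the $y_i$ are regular on $\M[1/p]$ at $z$.} By Sen theory, the squared difference of the $\sigma$-Hodge--Tate--Sen weights is an analytic function on the generic fibre of $R$. Such functions act on $\D\otimes\M$, because a power of $\mathfrak m_R$ maps $\M$ into $\mathfrak m_\Lambda\M$. This function agrees with $C_\sigma+1$ on the locally algebraic functions, which are dense in the locally analytic ones. So the two operators are equal (compare \cite{DPS}).

Let $K_\bullet$ be the Koszul complex of the $y_i$ on $\M[1/p]$. The ring $R[1/p]/(y)$ has a direct factor $\mathbb E$ at $z$. Let $H_j$ be the corresponding summand of $H_j(K_\bullet)$. By flatness, Lemma \ref{lem:GK} applies to each $H_j$.

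The Ext spectral sequence now shows that the $z$-part of the cohomology of $\mathrm{Hom}(K_\bullet,\Lambda')$ lies in degree $2d$, where it is $H'=\Ext^{2d}(H_0,\Lambda')$. Dualizing again gives $H_j=\Ext^{2d-j}(H',\Lambda')$. This vanishes for $j>0$, because $\Lambda'$ is Auslander regular. Also $H_0\ne0$, because $z$ occurs.

\emph{Step 2: expansion about $z$.} Take all $\omega_i=1$. Then $\D_s$ is a Noetherian Banach algebra, flat over $\Lambda'$ \cite[\S4]{ST}. Put $\M_s=\D_s\otimes\M$, with $s$ so small that $\N=\M_s/\p\M_s\neq0$. The submodule $\p\M_s$ is closed, and we choose a continuous linear section $\N\to\M_s$. By Step 1, this section identifies the $\p$-adic completion of $\M_s$ with $\N[[y]]$. We obtain a nonzero $R$-linear map $\Psi:\M_s\to\N[[y]]$.

Choose $u\in R$ with $u(z)\ne0$ and $u\p\subset(y)$. By the open mapping theorem, each $m\in\M_s$ satisfies $u(m-n)=\sum y_im_i$, with $n\in\N$ and $\|n\|,\|m_i\|\le C\|m\|$. Hence
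$$\textstyle\Psi(m)=n+u^{-1}\sum y_i\Psi(m_i).$$
The series $u^{-1}\in\mathbb E[[y]]$ converges near 0. By iteration, $\Psi$ is bounded for the Gauss norm $|\cdot|_\delta$ of a small radius $\delta\in|\mathbb E^\times|$. This norm is multiplicative. So $|T|_\delta\le C\|T\|$ for $T\in R$, where $\|T\|$ is the operator norm on $\M_s$. Taking powers, we may replace $C$ by 1.

\emph{Step 3.} Let $T\in I_K$. Its matrix entries are measures $\mu=\sum c_\alpha b^\alpha\in\Lambda$ which kill the polynomials of degree at most $K$. We have $c_\alpha=\int\binom t\alpha d\mu$, where $t_i$ are the coordinates of $\prod g_i^{t_i}$. Since $c$ is large, $t_i=\sum_jp^{j-C}P_j$ with integral-valued polynomials $P_j$ of degree at most $j$. Therefore $v_p(c_\alpha)\ge\max(0,K-C|\alpha|)$. It follows that $|T|_\delta\le\|T\|\le Cp^{-\varepsilon K}$.

The norm $|\cdot|_\delta$ defines a valuation of the complete local domain $R_0$, centred at its maximal ideal. Its residue field has transcendence degree $2d=\dim R_0-1$, so it is divisorial. By the theorem of Izumi and Rees \cite{HS}, such a valuation is bounded above by a linear function of the $\mathfrak m_{R_0}$-adic order. Hence $T$ has order at least $\varepsilon K-C$ in $R_0$. Evaluating at $\rho$ gives the result.
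\end{proof}

\section{An automorphy lifting theorem}\label{sec:lift}

Let $\pi$ be a holomorphic cuspidal representation of $GL_2$ over a totally real field $F$, of weight $k$, and let $L/F$ be a CM extension over which $\pi$ stays cuspidal. After a twist, its central character $\omega$ has finite order. Choose a Hecke character $\psi$ of $L$ extending $\omega^{-1}$, with infinity type $(z/|z|)^k$. The twist by $\psi$ of the base change of $\pi$ is algebraic, conjugate self-dual, weakly regular and odd. By \cite[\S9]{FP} and \cite[\S6.11]{BP}, it has a Galois representation $\rho_{\pi,L}$ which matches it at almost all primes. The Hodge--Tate--Sen weights of $\rho_{\pi,L}$ are integers which differ by $k_\sigma-1$.

Condition (H) is invariant under twisting, so it makes sense for $\bar r_x$.

\begin{theorem}\label{thm:lift}
Let $x$ be big of order $N>2$. Suppose that, for some $\lambda\mid p$, the restriction of $\bar r_x$ to a soluble extension $F$ of $F_N$ satisfies (H). Then $x$ is automorphic.
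\end{theorem}
\begin{proof}
The obstruction to lifting $r_x$ with determinant $\epsilon^{-1}$ lies in $\mathrm{Br}(F)[2]$, and it is trivial at the real places. We pass to a soluble extension with suitable completions, disjoint from the field cut out by $\bar r_x$ and $\zeta_p$. We may then assume that a lift $\rho$ exists and that $\bar\rho$ is trivial above $p$. Further quadratic extensions, inert above $p$, give the remaining assumptions of Section \ref{sec:approx}.

Let $T_\nu\in R$ be the Dirichlet coefficient of the universal deformation at the ideal $(\nu)$. Take $e$ and $M$ as in Lemma \ref{lem:square}, with $M$ divisible by $8p$ and by the primes of $S$. For $\nu\in1+M\cO_F$ put
$$a(\nu)=T_\nu(\rho)\,\nu^{(e-1)/2},$$
where the square roots are given by the $p$-adic binomial series. We check the hypotheses of Theorem \ref{thm:q}. The Hecke relations give (i). For $\nu\gg0$ we have $a(\nu)^2=\nu^e\tau((\nu))$, so Lemmas \ref{lem:r} and \ref{lem:square} give (ii).

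For (iii), fix $j$. By Proposition \ref{prop:est}, evaluation at $\rho$ modulo $p^j$ factors through $R/I_K$ for some $K\le Cj$. Lift it to a linear map $\mu:R/I_K\to\cO$. This is a linear combination of evaluations at newforms $g$ of weights $k_\sigma\le2K+2$. For each of them, the series $\sum T_\nu(g)\nu^{k/2-1}q^\nu$ over totally positive $\nu\equiv1\bmod M$ is a modular form of weight $k$ and of a fixed level $M'$.

Truncating the binomial series, choose a polynomial $\phi$ in the $\sigma(\nu)$, of degree $O(j)$ and divisible by each $\sigma(\nu)^K$, with $\phi(\nu)\equiv\nu^{(e-1)/2}\bmod p^j$. Then $\sum\mu(T_\nu)\phi(\nu)q^\nu$ lies in $\mathcal A_{Cj}$ and is congruent to $f=\sum a(\nu)q^\nu$ modulo $p^j$. A monomial $\nu^i$ of $\phi$ contributes a form of weight $2+2i$. So $\langle u\rangle$ replaces $\phi(\nu)$ by $\mathrm{N}(u)^2\phi(u^2\nu)$. In the limit we get $\langle u\rangle f=u^{e+1}f$.

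Theorem \ref{thm:q} now gives a modular form $\sum b(\nu)q^\nu$ of some weight $k$, with
$$b(\varpi)b(\nu)=b(\varpi\nu)+\varpi^{k-1}b(\nu/\varpi),\qquad b(\varpi)^2=\varpi^{k-1}\tau_{(\varpi)}$$
for totally positive prime elements $\varpi\equiv1\bmod M$. Decomposing it into adelic eigenforms, we find a holomorphic $\pi$ over $F$ with the following property.

\smallskip
$(*)$ \emph{$\tau(\pi_v)=\tau_v$ for almost all $v$ which split completely in some fixed finite Galois extension.}
\smallskip

Since $x$ is big, $\pi$ is cuspidal and not dihedral. Put $L=F(\zeta_N)$. By $(*)$ and (R), $\rho_{\pi,L}$ is a twist of $W(x)|_{G_L}$.

It remains to descend. Let $F/F'$ be the top cyclic step of the tower, with generator $\gamma$. The representations $\ad\pi$ and $\ad\pi^\gamma$ of $GL_3$ have the same base change to $L$ and trivial central character. Hence they are isomorphic, and $\pi^\gamma$ is a twist of $\pi$ \cite{Ram}. As $\pi$ is not dihedral, a twist of $\pi$ descends to $F'$ \cite{LR}. The descent is holomorphic and satisfies $(*)$.

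By induction we reach $F_N$, and there $W(x)=\rho_{\pi,L_N}\otimes\xi$. The character $\xi$ has integral Sen weights, so it is an algebraic Hecke character. Comparing the Sen weights gives the weight of $\pi$.
\end{proof}

To use this theorem repeatedly, we need to recover (H) from a form of arbitrary weight.

\begin{lemma}\label{lem:res}
Let $x$ be big and automorphic, and let $F$ be a soluble extension of $F_N$ of even degree over $\Q$. If $\bar r_x$ has nonsolvable image, then $\bar r_x|_{G_F}$ is modular.
\end{lemma}
\begin{proof}
Take a $p$-integral cuspform over $F$ belonging to $\pi$, with nonzero reduction. Multiply it by a form of large parallel weight whose expansion is congruent to 1. For totally positive $\varpi\equiv1$ modulo $p$ times the level, the action of $T_\varpi$ on expansions modulo $p$ is independent of the weight. The Deligne--Serre lemma gives a cuspidal $\pi'$ with all weights at least 3, such that $\tau(\pi'_v)\equiv\tau_v$ for these primes $v=(\varpi)$.

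Transfer $\pi'$ to $\mathbb B^\times$ and restrict to the group of elements of norm one. The Hecke operator of this group at $v$ has eigenvalue $q_v\tau(\pi'_v)-q_v-1$. At a small enough level the coefficient system is trivial modulo $p$. So the Deligne--Serre lemma gives a form with trivial coefficients and congruent eigenvalues. It occurs in the restriction of an automorphic representation of $\mathbb B^\times$ of parallel weight 2. That representation is not a character, since $\bar r_x$ has nonsolvable image. By (R), its projective residual representation is $\bar r_x$.
\end{proof}

\section{Modularity of $W(x)$}\label{sec:mod}

\subsection{An auxiliary prime}
For an integer $b\ge1$ put $\phi=f_1f_3(f_2f_4/f_5)^b$. Its orders along the ten boundary lines are $\pm1$ and $\pm b$. Its critical points on $X$ are the two points $P,P'$ with $u_1=u_2=u$ and $u^2+bu-1=0$.

In logarithmic coordinates, the Hessian of $\log\phi$ at these points has eigenvalues $-bu/(1-u)^2$ and $-bu(1+u^2)/(1-u^2)^2$. So both are nondegenerate. We have $\phi(P)\phi(P')=\pm1$, and $|\phi(P)|<1$ if $P$ is the point with $0<u<1$. Hence $\beta=\phi(P)/\phi(P')$ is not a root of unity.

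Let $\ell$ be a large prime which is inert in $\Q(\sqrt{b^2+4})$. Choose $j$ so that $\beta$ is not an $\ell^j$th power in $\Q_{\ell^2}$, and put
$$y=(1,b,1,b,-b)/\ell^j.$$
Let $\Omega$ be the maximal tame extension of $\Q_\ell(\zeta_{\ell^j})$, and let $\kappa$ be the Kummer character of $\beta^{1/\ell^j}$ on $G_\Omega$. It is nontrivial. Otherwise $\beta^{1/\ell^j}$ would lie in an abelian extension of $\Q_{\ell^2}$, and $\beta$ would be an $\ell^j$th power.

\begin{lemma}\label{lem:dih}
Suppose that $Nx=0$ and $\ell\equiv1\bmod N$, and let $\lambda\nmid\ell$. Then $x+y$ is generic, and $r_{x+y}|_{G_\Omega}$ is conjugate to $\mathrm{diag}(\kappa,1)$. On $G_{L_{N\ell^j}}$, the reduction $\bar r_{x+y}$ is absolutely irreducible and its image has an element of order $\ell$.
\end{lemma}
\begin{proof}
The point $y$ is generic and its order is prime to that of $x$, so $x+y$ is generic. Put $\delta^2=\ell^{j-1}(\zeta_\ell-1)^\ell$. On the closed polydisc $P+\delta U$, $|U|\le1$, we have $\phi/\phi(P)=1+\delta^2Q(U)+O(\delta^3)$, with $Q$ nondegenerate modulo $\ell$. This function has an $\ell^{j-1}$th root $1+(\zeta_\ell-1)^\ell(Q(U)+\cdots)$. Write an $\ell$th root of the latter as $1+(\zeta_\ell-1)Z$. We get an \'etale cover of the formal affine plane, with reduction $Z^\ell-Z=Q(U)$.

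The sheaf $\mathcal L_x$ is constant on the polydisc over $\Omega$. So the cohomology of $\mathcal L_{x+y}$ on the polydisc is that of the Artin--Schreier sheaf of $Q$, twisted by the Kummer character of $\phi(P)$ \cite{Hub}. It has rank one, and $H^2_c\to H^2$ is an isomorphism. The same holds at $P'$. If $\mathbb D$ is the disjoint union of the two polydiscs, the isomorphism $H^2_c(\mathbb D)\to H^2(\mathbb D)$ factors through $W(x+y)$. Comparing dimensions gives the restriction to $G_\Omega$.

For $g\in G_{\Q_\ell}$ and $h\in G_\Omega$ we have
\begin{equation}\label{eq:conj}
\kappa(ghg^{-1})=\kappa(h)^{\pm\epsilon(g)},
\end{equation}
with the plus sign exactly when $g$ fixes $P$. A Frobenius element over $\Q_\ell(\zeta_{\ell^j})$ lies in $G_{L_{N\ell^j}}$, and by \eqref{eq:conj} it exchanges the two eigenlines. Since $\kappa$ stays nontrivial modulo $\lambda$, the last assertion follows.
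\end{proof}

\begin{lemma}\label{lem:two}
Let $b=1$, $\ell\equiv7\bmod40$ and $\lambda\mid2$. Then $\bar r_y$ has nonsolvable image.
\end{lemma}
\begin{proof}
Put $F=F_{\ell^j}$, which has odd degree, and $L=L_{\ell^j}$.

We first show that $\bar r_y(c)\ne1$ for each complex conjugation $c$. The pairing $\langle w,cw'\rangle$ is perfect on the integral cohomology. By the construction of $r_y$, it would be alternating modulo $\lambda$ if $\bar r_y(c)$ were trivial. In the blown-up surface, the square $0<u_1,u_2<1$ is a pentagon fixed by $c$. The monodromy about each of its five sides is the same primitive $\ell^j$th root of unity $\zeta$. By \cite{KY}, its twisted self-intersection number is, up to sign,
$$1+\frac5{\zeta-1}+\frac5{(\zeta-1)^2}=\frac{\zeta^2+3\zeta+1}{(\zeta-1)^2}.$$
This is a unit at $\lambda$, so the pairing is not alternating.

Suppose that the image is solvable. By Lemma \ref{lem:dih} and Dickson's classification, it is dihedral of twice odd order. Let $\eta$ be the resulting quadratic character of $F$. It is totally odd, and unramified at the finite places not dividing $2\ell$. Let $\mathfrak l$ be the unique prime of $F$ above $\ell$.

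By \eqref{eq:conj}, $\eta$ is ramified at $\mathfrak l$, so $\eta_{\mathfrak l}(-1)=-1$. Also by \eqref{eq:conj}, $\eta\circ\mathrm N_{L/F}$ is unramified and nontrivial there. The element $\sqrt{-\ell}\in L$ has odd valuation and norm $\ell$, so $\eta_{\mathfrak l}(\ell)=-1$. Thus $\eta_{\mathfrak l}(-\ell)=1$. The other finite places also give $\eta_v(-\ell)=1$, since $-\ell$ is a square in $\Q_2$. The real places contribute $-1$, contradicting the product formula.
\end{proof}

If $\bar r_x$ has nonsolvable image with an element of prime order greater than 5, then $x$ is big. Indeed, a proper algebraic subgroup of $PGL_2$ in characteristic zero is solvable or is $A_5$.

\subsection{Proof of Theorem \ref{thm:W}}
\begin{prop}\label{prop:odd}
Let $x,x'$ be big, of orders greater than 2, and let $x-x'$ have odd order. If $x$ is automorphic, so is $x'$.
\end{prop}
\begin{proof}
Let $N$ kill $x$ and $x'$, and choose $b$ with $\sqrt{b^2+4}\notin L_N$. By Larsen's theorem \cite{Lar}, for a set of primes $\ell$ of density one, the images of $\bar r_x$ and $\bar r_{x'}$ at $\lambda\mid\ell$ contain conjugates of $PSL_2(\F_\ell)$. Choose a large such $\ell$ which is $1$ modulo $N$ and inert in $\Q(\sqrt{b^2+4})$. With $y$ as above, form a chain
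$$x,\quad x+y,\quad\dots,\quad x'+y,\quad x'$$
in which each middle step changes the $p$-primary part for one odd prime $p\mid N$. For the first and last steps put $p=\ell$. By \eqref{eq:cong}, neighbours are congruent modulo $\lambda\mid p$. We show by induction that each big member is automorphic.

At each step the residual representation is irreducible over $L_{N\ell^j}$, which contains $\zeta_p$, and its projective image has an element of order $\ell$. This follows from Lemma \ref{lem:dih} or from the choice of $\ell$. If the image is solvable, it is dihedral. It then lifts to a totally odd dihedral Artin representation, and so is modular. If the image is nonsolvable, the preceding member is big, hence automorphic. Then Lemma \ref{lem:res} and (R) give residual modularity over a soluble extension. In both cases Theorem \ref{thm:lift} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
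Suppose first that $x$ is not big. If $W(x)^{ss}$ is reducible or induced, then (a) holds because it is de Rham. Otherwise $r_x$ has finite image, and lifts to a totally odd Artin representation. This comes from a form of parallel weight one \cite{PS}, and (b) holds.

Now let $x$ be big. We start from $x_0=(1,1,1,1,-1)/5$. The group $\G_5=\G^1(5)\cap\G^0(25)$ is a congruence subgroup. By Lemma \ref{lem:scholl}, $W(x_0)$ comes from a weight 3 newform whose level is a power of 5. This form has no complex multiplication, since no imaginary quadratic field is unramified outside 5. So $x_0$ is big and automorphic.

Take $y$ as in Lemma \ref{lem:two}. It is big, and it is automorphic by Proposition \ref{prop:odd}. Since $W(y)$ is an eigenspace for $\G_{\ell^j}$, the corresponding form has parallel weight 3.

At a prime above 2 with residue field $\F_q$, the Frobenius trace of this compatible system is $-\sum_{t\in\F_q^\times}\chi(t)a_t$. Here $\chi\ne1$, and $a_t$ is the trace for the curve $Y^2+(1-t)UY-tY=U^3-tU^2$. The Hasse invariant of this curve is $1-t$, so $a_t$ is odd exactly when $t\ne1$. The trace is therefore congruent to 1 modulo 2. By local-global compatibility, the form is nearly ordinary at 2 after a soluble base change.

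Let $x_{(2)}$ be the 2-primary part of $x$. By \eqref{eq:cong}, (R) and Lemma \ref{lem:two}, the point $y+x_{(2)}$ is big and satisfies (H) with $p=2$ over a soluble extension. It is automorphic by Theorem \ref{thm:lift}. Finally, $x-(y+x_{(2)})$ has odd order, so Proposition \ref{prop:odd} shows that $x$ is automorphic.
\end{proof}

\subsection{The three-term congruences}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) follows from Lemma \ref{lem:scholl} and Theorem \ref{thm:W}. The Hodge--Tate weights at $\sigma$ are $\{0,2\}$ if $\dim S_3(\G,\chi^\sigma)=1$, and are equal otherwise.

The Scholl representation is the sum, over Galois orbits of characters, of the representations induced from the $\W_\chi$ \cite[Proposition 2.6]{Lon}. If $\dim\W_\chi=1$, then $\W_\chi$ is an algebraic Hecke character. If $\dim\W_\chi=2$ and $\chi$ is quadratic, then $x_\chi=(\frac12,\dots,\frac12)$, and $\W_\chi$ comes from a twist of $\eta(4z)^6$ \cite{LLY}. Part (1) now follows by automorphic induction from cyclotomic fields \cite{AC}.

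By Scholl's theory, in the form \cite[Lemma 2.4 and Theorem 2.11]{Lon}, the congruence \eqref{eq:asd} holds with the characteristic polynomial of Frobenius on $\W_\chi$. By (2), this is a Hecke polynomial of $\Pi_\chi$.

Finally, let $p\equiv-1\bmod N$ and $\dim S_3(\G,\chi)=1$. Let $V$ be the sum of the $\chi$- and $\bar\chi$-parts of Scholl's $p$-adic space. Frobenius exchanges the two parts and multiplies the cup product by $p^2$. As in Lemma \ref{lem:r}, it acts on $V=V_1\otimes V_2$ as $\alpha\otimes\beta$. Over $\overline\Q_p$ we may normalize $\beta^2=1$. Then $\det\alpha=-p^2$ and $(\Tr\alpha)^2=A-2p^2$.

The cuspforms make up an isotropic plane which meets each of the two parts in a line. So this plane is $w\otimes V_2$ for some $w\in V_1$. The two eigenvectors of $\beta$ give a basis of cuspforms, killed respectively by the characteristic polynomials of $\alpha$ and $-\alpha$ evaluated at Frobenius. Scholl's argument \cite[\S5]{Sch} turns these relations into the stated congruences.
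\end{proof}

\end{document}
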